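\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\sym}{{\rm sym}}
\newcommand{\hf}{\tfrac12}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Am}{\mathcal{A}}

\begin{document}

\title[Moments beyond the fourth]{Moments of Eisenstein series and Hecke Maass forms beyond the fourth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Iwaniec--Sarnak conjecture for $L^p$-norms on the modular surface for some exponents $p>4$. On compact sets, the Eisenstein series with spectral parameter $T$ has $L^5$-norm $O(T^\epsilon)$, and every Hecke Maass cusp form has $L^p$-norm $O(T^\epsilon)$ for an absolute constant $p>4$. Both results are unconditional. We also bound the sixth moment by a mean value of $L$-functions, and deduce that the Generalized Lindel\"of Hypothesis implies the conjecture for all $p\le 6$.
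\end{abstract}

\maketitle

\section{Introduction}

A basic question about automorphic forms of large eigenvalue is how often they take large values. Let $X=\Gamma\backslash\mathbb{H}$, where $\Gamma=PSL_2(\mathbb{Z})$, and let $d\mu=y^{-2}dxdy$. Let $f$ be either an $L^2$-normalized Hecke Maass cusp form of eigenvalue $\frac14+T^2$, or the Eisenstein series $E(z,\frac12+iT)$. The Random Wave Conjecture \cite{Be, HR} predicts that on a compact set $\Omega$ the normalized moments of $f$ tend to those of a Gaussian. The corresponding upper bound is the conjecture of Iwaniec and Sarnak \cite{IS, Sa}, that
\begin{equation}\label{conj}
\int_\Omega |f(z)|^p\,d\mu(z)\ll_{\Omega,p,\epsilon}T^\epsilon
\end{equation}
for every $p\ge2$ and $\epsilon>0$.

The case $p=4$ is now well understood. For Eisenstein series, (\ref{conj}) is due to Spinu \cite{Sp} and Humphries \cite{Hu}. Djankovi\'c and Khan expressed the regularized fourth moment as a mean value of $L$-functions \cite{DK1}, and then obtained asymptotic formulas \cite{DK2, DK3}. For cusp forms, Buttcane and Khan \cite{BK} proved an asymptotic under the Generalized Lindel\"of Hypothesis (GLH). Following work of Humphries and Khan \cite{HK}, Ki \cite{Ki} proved (\ref{conj}) for $p=4$ unconditionally, and Zhu \cite{Zh} has recently obtained the asymptotic.

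All of these works start from Parseval's identity for $|f|^2$, which is special to $p=4$. As far as we know, (\ref{conj}) has not been proved for any $p>4$,  even under GLH. Interpolating with the sup-norm bounds of Blomer \cite{Bl} and of Iwaniec and Sarnak \cite{IS} gives $T^{(p-4)/3+\epsilon}$ for Eisenstein series and $T^{5(p-4)/12+\epsilon}$ for cusp forms. See \cite{HH} for a recent account of $L^p$ bounds. Our first two results pass the exponent $4$ with no loss.

\begin{thm}[Fifth moment of Eisenstein series]\label{ThmEis}
Let $\Omega\subset\mathbb{H}$ be compact. For $T\ge2$ and any $\epsilon>0$, we have
$$
\int_\Omega|E(z,\hf+iT)|^5\,d\mu(z)\ll_{\Omega,\epsilon}T^\epsilon .
$$
\end{thm}

\begin{thm}[Cusp forms beyond the fourth moment]\label{ThmCusp}
There is an absolute constant $p>4$ such that for every compact $\Omega\subset\mathbb{H}$, every $L^2$-normalized Hecke Maass cusp form $f$ of eigenvalue $\frac14+T^2$, and any $\epsilon>0$, we have
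$$
\int_\Omega|f(z)|^p\,d\mu(z)\ll_{\Omega,\epsilon}T^\epsilon .
$$
\end{thm}

Both proofs rest on an inequality, Proposition \ref{PropTail}, which bounds the contribution of large values to the fourth moment by a part of Parseval's sum for $|f|^2$. This part is away from the bottom of the spectrum and away from the bulk range, which together carry the main term. A power saving there gives (\ref{conj}) for some $p>4$.

Let $\{u_j\}$ be an orthonormal basis of Hecke Maass cusp forms with eigenvalues $\frac14+t_j^2$, and put
$$
\LL(u_j)=L(\hf,u_j)L(\hf,\sym^2f\times u_j),\qquad \LL(t)=|\zeta(\hf+it)L(\hf+it,\sym^2f)|^2 .
$$
When $f$ is the Eisenstein series, $L(s,\sym^2f)$ means $\zeta(s)\zeta(s+2iT)\zeta(s-2iT)$, and $\LL(u_j)=L(\frac12,u_j)^2|L(\frac12+2iT,u_j)|^2$. In that case the saving that we need comes from Jutila and Motohashi \cite{JM}. For cusp forms we have to prove it.

\begin{thm}[Power saving for a mean value of $L$-functions]\label{ThmMean}
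There is an absolute constant $\delta>0$ such that for every Hecke Maass cusp form $f$ of eigenvalue $\frac14+T^2$, any $\epsilon>0$ and $1\le U\le T^{1-\epsilon}$, we have
$$
\frac1{TU}\sum_{U\le t_j\le2U}\LL(u_j)\ll_\epsilon T^\epsilon\Big(U^{-\delta}+\Big(\frac UT\Big)^\delta\Big).
$$
\end{thm}
\noindent Ki's theorem gives the bound $T^\epsilon$. The closest earlier result is \cite[Theorem 1.2]{Zh}, which saves a power of a logarithm in a related mean square of shifted convolution sums. That estimate has no factor $T^\epsilon$, so it is not contained in ours. Our proof is different. It shows that the microlocal lift of $f$ cannot concentrate on a few geodesic tubes, using Hecke operators in the spirit of Bourgain and Lindenstrauss \cite{BL}.

Our last result is an analogue for the sixth moment, as an upper bound, of \cite[Theorem 1.1]{DK1}. It involves the same $L$-functions with a different weight.

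\begin{thm}[Sixth moment in terms of $L$-functions]\label{ThmSix}
Let $f$ be a cusp form or Eisenstein series as above, with $T\ge2$, and let $\Omega$ be compact. For any $\epsilon>0$, we have
\begin{equation}\label{six}
\int_\Omega|f|^6\,d\mu\ll_{\Omega,\epsilon}T^\epsilon\Big(1+\sum_{t_j\le T}\frac{\LL(u_j)}{t_j^2}+\int_0^T\frac{\LL(t)}{1+t^2}\,dt\Big).
\end{equation}
In particular, GLH implies (\ref{conj}) for all $p\le6$. Unconditionally, we have
\begin{equation}\label{sixavg}
\frac1T\int_T^{2T}\int_\Omega|E(z,\hf+i\tau)|^6\,d\mu(z)\,d\tau\ll_{\Omega,\epsilon}T^\epsilon .
\end{equation}
\end{thm}
\noindent The proof resembles Heath-Brown's treatment of the twelfth moment of $\zeta(s)$ \cite{HB}, in that large values are detected by short mean squares. That the mass in small balls controls $L^p$-norms was observed by Hezari and Rivi\`ere \cite{HeR} and by Sogge \cite{So2}. They use a bound valid for every ball of one radius. We use a stopping time, and so need only the variance.

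All of these results are upper bounds. We do not obtain the asymptotics predicted by the Random Wave Conjecture, and the case $p=6$ for an individual form remains conditional. The constants $p-4$ and $\delta$ in Theorems \ref{ThmCusp} and \ref{ThmMean} are small, and we have not computed them.

\section{Eisenstein series and cusp forms}

We may assume that $T$ is large and, after multiplying by a constant of modulus one, that $f$ is real. We write $A\lesssim B$ if $A\ll_\epsilon T^\epsilon B$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $O(T^{-B})$ for every $B$. Implied constants may depend on $\Omega$, and $\Omega'$ denotes the closed $1$-neighbourhood of $\Omega$. The integral of $f^2$ over any fixed compact set is $\lesssim1$; for Eisenstein series this follows from the Maass--Selberg relation.

We use without comment the convexity bounds and the upper bounds at the edge of the critical strip which follow from \cite{Li}, and the lower bound of Hoffstein and Lockhart \cite{HL} for symmetric square $L$-functions at $1$. The following expansion is well known; see \cite{Yo, Hu, DK1}.

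\begin{lem}\label{LemExp}
We have $f^2=b+F$, where $b\lesssim1$ on compact sets, and $F\in L^2(X)$ has mean zero and norm $O(T^{C})$ for an absolute constant $C$. For $t_j,|t|\le T$, we have
\begin{equation}\label{coeff}
|\langle F,u_j\rangle|^2\lesssim\frac{\LL(u_j)}{Tt_j}\lesssim|\langle F,u_j\rangle|^2,\qquad |\langle F,E(\cdot,\hf+it)\rangle|^2\lesssim\frac{\LL(t)}{T(1+|t|)} .
\end{equation}
\end{lem}

\begin{proof}
For a cusp form take $b=3/\pi$. Then (\ref{coeff}) follows from Watson's formula \cite{Wa}, the Rankin--Selberg integral and Stirling's formula.

For the Eisenstein series, let $\varphi$ be the scattering function and let $E^\flat(z)$ be the constant term in the Laurent expansion of $E(z,s)$ at $s=1$. Take
$$
b(z)=2E^\flat(z)+2\,{\rm Re}\big(\varphi(\hf-iT)E(z,1+2iT)\big)+c_T .
$$
Then $F\ll_T\log y$ in the cusp. By the Maass--Selberg relation, $F$ has mean zero for a constant $c_T\ll\log T$. Also $E(z,1+2iT)\lesssim1$ on compact sets, by the Phragm\'en--Lindel\"of principle for the Epstein zeta function. The inner products of $F$ with $u_j$ and $E(\cdot,\frac12+it)$ are the regularized inner products of $f^2$. These are given by unfolding and by Zagier's formula for three Eisenstein series \cite[p.~431]{Za}; see \cite[Sections 3 and 4]{DK1}. Stirling's formula now gives (\ref{coeff}), and together with convexity it gives the bound for $\|F\|_2$.
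\end{proof}

We denote by $\nu$ the spectral measure of $F$, so that for $I\subset[0,\infty)$
$$
\nu(I)=\sum_{t_j\in I}|\langle F,u_j\rangle|^2+\frac1{2\pi}\int_I|\langle F,E(\cdot,\hf+it)\rangle|^2dt .
$$

\section{Local averages and large values}

Fix an even function $\kappa\in C_c^\infty(-2,2)$ which equals $1$ on $[-1,1]$ and is non-increasing on $[0,2]$. For $K\ge1$, let $\MM_K$ be the invariant integral operator on $\mathbb{H}$ whose kernel is the multiple of $\kappa(Kd(z,w))$ with total mass one. Its Selberg transform satisfies
\begin{equation}\label{hK}
h_K(t)\ll_B(1+|t|/K)^{-B},\qquad 1-h_K(t)\ll(1+t^2)K^{-2}
\end{equation}
for real $t$ and any $B$. We put
$$
A_K=\MM_K(f^2).
$$
This is the mean square of $f$ on a ball of radius about $1/K$. Part (c) of the next lemma is Sogge's localized estimate \cite{So2}.

\begin{lem}\label{LemLocal}
Let $1\le K\le K'\le T$ and $z\in\mathbb{H}$.

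{\rm (a)} If $K\ge4$ and $d(z,w)\le2/K$, then $A_K(z)\ll A_{K/4}(w)$.

{\rm (b)} We have $A_{K'}(z)\ll(K'/K)A_K(z)$ and $f(z)^2\ll(T/K)A_K(z)$.

{\rm (c)} We have $\int_{B(z,1/(2K))}f^6\,d\mu\ll TK^{-3}A_K(z)^3$.
\end{lem}

\begin{proof}
Part (a) follows by comparing kernels. For (b), let $\lambda=\frac14+T^2$ and
$$
J(r)=\int_{B(z,r)}(|\nabla f|^2+\lambda f^2)\,d\mu .
$$
Let $Z=\sinh r\,\partial_r$ in polar coordinates at $z$. The vector field $2(Zf)\nabla f+(\lambda f^2-|\nabla f|^2)Z$ has divergence $2\lambda f^2\cosh r$, so $2\lambda\int_{B(z,r)}f^2\le J'(r)\sinh r$. By Green's formula,
$$
J(r)=2\lambda\int_{B(z,r)}f^2+\int_{\partial B(z,r)}f\,\partial_rf\le(\sinh r+T^{-1})J'(r).
$$
Hence $J(r')\ll(r'/r)J(r)$ for $1/T\le r'\le r\le1$. Caccioppoli's inequality gives $J(r)\ll T^2\int_{B(z,2r)}f^2$. Taking $r'=2/K'$ and $r=1/(2K)$ proves the first bound when $K'\ge4K$, and otherwise it is trivial. The second bound follows, because the mean value property gives $f(z)^2\ll A_T(z)$.

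For (c), let $r=1/K$, and let $u$ be $f$ times a smooth cutoff which equals $1$ on $B(z,r/2)$ and is supported in $B(z,3r/4)$. View $u$ as a function on a fixed compact hyperbolic surface of injectivity radius greater than $1$. By \cite{So1}, the projection onto frequencies in $[m,m+1]$ has norm $O((1+m)^{1/6})$ from $L^2$ to $L^6$. Since
$$
\sum_{m\ge0}\frac{(1+m)^{1/3}}{1+r^2T^{-2}(m^2-T^2)^2}\ll \frac{T^{1/3}}r,
$$
the Cauchy--Schwarz inequality gives
$$
\|u\|_6\ll T^{1/6}r^{-1/2}\big(\|u\|_2+rT^{-1}\|(\Delta-\lambda)u\|_2\big)\ll T^{1/6}r^{-1/2}\|f\|_{L^2(B(z,r))}.
$$
The last step is Caccioppoli's inequality again. Now take sixth powers.
\end{proof}

We next prove a Euclidean large values estimate. It combines the $L^4$ orthogonality of Fefferman and C\'ordoba \cite{Fe, Co} with the broad--narrow decomposition of Bourgain and Guth \cite{BG}, and is related to the high--low method of \cite{GMW}. We take Fourier transforms with respect to $e^{ix\cdot\xi}$.

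\begin{lem}\label{LemEuc}
Let $\epsilon>0$, $B>2$ and $n\ge2$. Suppose that $g\in L^2(\mathbb{R}^2)$ has Fourier transform supported in $||\xi|-1|\le n^{-2}$, and put
$$
a(x)=n^{-2}\int|g(x-x')|^2(1+|x'|/n)^{-B}dx' .
$$
There is $c=c(\epsilon,B)>0$ such that for all $V>0$,
$$
V^4\,|\{x:|g(x)|>V\}|\ll_{\epsilon,B}n^\epsilon\int_{a(x)\ge cV^2n^{-1-\epsilon}}a(x)^2dx .
$$
\end{lem}

\begin{proof}
Fix a large integer $D=D(\epsilon)$, and define $J$ by $D^{J-1}\le n<D^J$. For $1\le j\le J$, divide the unit circle into $D^j$ equal arcs of level $j$, so that the partitions are nested. We reserve the letter $\theta$ for arcs of level $J$. Write $g=\sum g_\theta$ with $\hat g_\theta=m_\theta\hat g$, where $m_\theta$ is a smooth bump at scale $1/n$ whose angular support is $\theta$ enlarged by a third of its length on each side. Put $g_\tau=\sum_{\theta\subset\tau}g_\theta$ and $S=\sum|g_\theta|^2$.

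If $\sum|c_\theta|^2=1$, then Plancherel's theorem, applied to $\sum c_\theta m_\theta$ and its derivatives, gives $\int|\sum c_\theta\check m_\theta(x)|^2(1+|x|/n)^Bdx\ll n^{-2}$. By duality, $S(x)\ll a(x)$. So it suffices to prove the lemma with $S$ in place of $a$.

Let $\tau$ have level less than $J$. At any point, either some child $\tau'$ of $\tau$ has $|g_{\tau'}|\ge|g_\tau|/4$, or two non-adjacent children both have $|g_{\tau'}|\ge|g_\tau|/(4D)$. Put $V_1=4^{-J}D^{-2}V$, which is $\gg Vn^{-\epsilon/8}$ if $D$ is large. By iteration, at a point where $|g|>V$ either $|g_\theta|\ge V_1$ for some $\theta$, or
\begin{equation}\label{broad}
\min(|g_{\tau_1}|,|g_{\tau_2}|)\ge V_1
\end{equation}
for two non-adjacent children $\tau_1,\tau_2$ of some arc $\tau$. In the first case $S\ge V_1^2$, and Chebyshev's inequality suffices.

Now fix $\tau_1,\tau_2$ of level $j$. Put $H=D^j$ and $q=\sum_{\theta\subset\tau_1\cup\tau_2}|g_\theta|^2$. Let $\Pi$ be the rectangle centred at the origin with side $1/n$ tangent to $\tau$ and side $1/(nH)$ normal to $\tau$. Each $\hat g_\theta$ occurring in $q$ is supported in a translate of a bounded dilate of $\Pi$. Tile the plane by rectangles $P$ dual to $\Pi$. Choose Schwartz functions $\phi_P$, translates of one another, such that $|\phi_P|\ge1$ on $P$, $\hat\phi_P$ is supported in $\Pi$, and $\sum_P|\phi_P|^2\ll1$.

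Let $\theta_i\subset\tau_i$ have midpoint at angle $\alpha_i$. A point $\xi$ in the Fourier support of $\phi_Pg_{\theta_1}g_{\theta_2}$ satisfies
$$
|\xi|=2\cos\frac{\alpha_1-\alpha_2}2+O\Big(\frac1{nH}\Big),\qquad\arg\xi=\frac{\alpha_1+\alpha_2}2+O\Big(\frac1n\Big).
$$
Since $\alpha_1-\alpha_2$ has fixed sign and size $\asymp1/H$, the point $\xi$ determines $\alpha_1$ and $\alpha_2$ up to $O(1/n)$. So these supports have bounded overlap, and
\begin{equation}\label{bilin}
\int_P|g_{\tau_1}g_{\tau_2}|^2\ll\int|\phi_P|^2q^2 .
\end{equation}
Suppose that (\ref{broad}) holds at some point of $P$. At that point $q\gg V_1^2/n$, by Cauchy--Schwarz. The function $\phi_Pq$ has Fourier support in a bounded dilate of $\Pi$, so Bernstein's inequality shows that the integral on the right of (\ref{bilin}) is $\gg|P|(V_1^2/n)^2$. For small $c_1>0$, the set where $q<c_1V_1^2/n$ therefore contributes at most half of it. Summing over $P$, we see that the set where (\ref{broad}) holds has measure
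$$
\ll V_1^{-4}\int_{S\ge c_1V_1^2/n}q^2 .
$$
The sum of $q^2$ over the pairs of one level is $O(S^2)$, and there are $O(\log n)$ levels.
\end{proof}

\begin{prop}\label{PropTail}
Fix $\eta>0$. Let $T^\eta\le N\le T^{1/3}$, $V\ge N$ and $1\le K_0\le T/N$. Suppose that $A_{K_0}\le T^{-\eta}V^2/N$ on $\Omega'$. Then
$$
V^4\,\mu\{z\in\Omega:|f(z)|>V\}\lesssim\frac1T+\int_0^{T^{1+\eta/2}/N}\min\Big(1,\frac{1+t}{K_0}\Big)^4d\nu(t).
$$
\end{prop}

\begin{proof}
Let $0<\epsilon<\eta/10$, and put $K=T/N$, $n=NT^{-\epsilon}$ and $R=nN\le T^{2/3}$. Cover $\Omega$ by balls $B(z_0,R/T)$ whose triples have bounded overlap. For one of them, let
$$
u(x)=f(\exp_{z_0}(x/T)),\qquad g_0(x)=\kappa(|x|/R)u(x).
$$
In normal coordinates the metric is Euclidean up to second order, and $(R/T)^2\le1/R$. So if $\Delta_0=\partial_1^2+\partial_2^2$, the eigenvalue equation reads
$$
(\Delta_0+1)u=R^{-1}\sum_{|\beta|\le2}c_\beta(x/R)\partial^\beta u\qquad(|x|\le3R),
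$$
where the $c_\beta$ and all their derivatives are bounded. By induction and interior elliptic estimates,
$$
\|(\Delta_0+1)^mg_0\|_{H^2}\ll_mR^{-m}\|u\|_{L^2(|x|\le3R)}\ll R^{-m}T^2 .
$$
Let $\hat g$ be the restriction of $\hat g_0$ to $||\xi|-1|\le n^{-2}$. Since $R=n^2T^\epsilon$, the difference $g-g_0$ is negligible in $L^2$ and in $L^\infty$.

Apply Lemma \ref{LemEuc} to $g$, with $V/2$ in place of $V$. If $B$ is large, then
$$
a(x)\ll T^{2\epsilon}A_K(\exp_{z_0}(x/T))\,1_{|x|\le3R}+T^{-1}.
$$
Summing over the balls, we get
$$
V^4\,\mu\{z\in\Omega:|f(z)|>V\}\ll T^{5\epsilon}\int_{\Omega'\cap\{A_K\ge T^{-4\epsilon}V^2/N\}}A_K^2\,d\mu .
$$
On the domain of integration, $A_{K_0}$, $\MM_Kb$ and $\MM_{K_0}b$ are all $o(A_K)$. Hence $A_K\ll|(\MM_K-\MM_{K_0})F|$ there, and the integral is $\ll\int|h_K-h_{K_0}|^2d\nu$. We finish by using (\ref{hK}).
\end{proof}

\section{Proof of Theorem \ref{ThmEis}}

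In this section $f$ is the Eisenstein series. For $1\le U\le T$, we have the bounds
\begin{align}
\sum_{t_j\le U}|L(\hf+2iT,u_j)|^2&\lesssim U^2+T^{2/3},\label{Jut}\\
\sum_{t_j\le U}L(\hf,u_j)^2|L(\hf+2iT,u_j)|^2&\lesssim U^2+T^{4/3},\label{JutMot}
\end{align}
due to Jutila \cite{Ju} and to Jutila and Motohashi \cite[Theorem 2]{JM} respectively; see also \cite[Section 3]{Hu}. Weyl's bound and the fourth moment of $\zeta(s)$ give $\int_0^U\LL(t)dt\lesssim UT^{2/3}\le U^2+T^{4/3}$. So by (\ref{coeff}) and (\ref{JutMot}),
\begin{equation}\label{nuEis}
\nu([U-1,2U])\lesssim\frac UT+\frac{T^{1/3}}U\qquad(1\le U\le T/2).
\end{equation}
The second term is large when $U$ is small. The next lemma allows us to remove that range.

\begin{lem}\label{LemPoint}
For $T^{1/3}\le K\le T$, we have $A_K\lesssim KT^{-1/3}$ on compact sets.
\end{lem}

\begin{proof}
We first show that for $z$ in a compact set and $1\le U\le T$,
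\begin{equation}\label{pretrace}
\sum_{t_j\le U}L(\hf,u_j)^2|u_j(z)|^2+\int_0^U|\zeta(\hf+it)|^4|E(z,\hf+it)|^2dt\lesssim U^2 .
\end{equation}
By the approximate functional equation and Mellin inversion, it is enough to prove this with $L(\frac12,u_j)$ replaced by $|\sum_{n\le UT^\epsilon}a_n\lambda_j(n)n^{-1/2}|$, where $|a_n|\le1$ and the $\lambda_j(n)$ are the Hecke eigenvalues, and similarly for $|\zeta(\frac12+it)|^2$. Apply the Hecke relations and the pre-trace formula for $\MM_{CU}^2$, where $C$ is large enough that $h_{CU}\ge\frac12$ on $[0,U]$. By positivity, this gives the bound
$$
\lesssim U^2\sum_{l\le U^2T^{2\epsilon}}\frac1l\,\#\{\gamma\in M_2(\mathbb{Z}):\det\gamma=l,\ d(z,\gamma z)\ll1/U\}.
$$
The matrices with $l\le L$ have norm $O(L^{1/2})$ and lie within $O(L^{1/2}/U)$ of a two-dimensional subspace of $M_2(\mathbb{R})$. Their number is therefore $O(L(1+L/U^2))$, and (\ref{pretrace}) follows.

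By Lemma \ref{LemLocal}(b) we may take $K=T^{1/3}$. Expand $\MM_KF(z)$ spectrally. The parameters larger than $T^{1/3+\epsilon}$ contribute a negligible amount. By (\ref{coeff}), (\ref{Jut}), (\ref{pretrace}) and Cauchy--Schwarz, the cusp forms with $t_j\asymp U\le T^{1/3+\epsilon}$ contribute
$$
\lesssim(TU)^{-1/2}(U^2+T^{2/3})^{1/2}\,U\ll T^{2\epsilon}.
$$
The continuous spectrum is treated in the same way. In place of (\ref{Jut}) we use Iwaniec's bound $\int_{|t-2T|\le T^{2/3}}|\zeta(\frac12+it)|^4dt\lesssim T^{2/3}$ from \cite{Iw}.
\end{proof}

Lemmas \ref{LemPoint} and \ref{LemLocal}(b) recover Blomer's bound $f\lesssim T^{1/3}$ on $\Omega$. Fix a small $\eta>0$ and let $T^{2\eta}\le V\le T^{1/3+\eta}$. Take $N=VT^{-\eta}$ and $K_0=NT^{1/3}$. Then $A_{K_0}\lesssim N=T^{-2\eta}V^2/N$ on $\Omega'$. So Proposition \ref{PropTail} applies, and with (\ref{nuEis}) it gives
$$
V^4\,\mu\{z\in\Omega:|f(z)|>V\}\lesssim\frac{T^{\eta/2}}N+\frac{T^{1/3}}{K_0}\ll\frac{T^{2\eta}}V .
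$$
Summing over dyadic $V$, we obtain $\int_\Omega|f|^5d\mu\lesssim T^{10\eta}$. Since $\eta$ is arbitrary, this proves Theorem \ref{ThmEis}.

\section{Wave packets}\label{SecPackets}

In this section and the next, $f$ is a cusp form with Hecke eigenvalues $\lambda(n)$. We have
\begin{equation}\label{sixth}
\sum_{n\le x}\lambda(n)^6\ll_\epsilon x(xT)^\epsilon .
\end{equation}
Indeed, by the Kim--Sarnak bound \cite{Kim}, the Euler factor at $p$ of $\sum\lambda(n)^6n^{-s}$ is $1+O((1+\lambda(p^3)^2)p^{-s})$ for $s>1$. So at $s=1+\epsilon$ the series is bounded by a fixed power of $\zeta(s)L(s,\sym^3f\times\sym^3f)$, which is $\lesssim1$ by \cite{KS} and \cite{Li}.

\smallskip

Let $G=PSL_2(\mathbb{R})$ and $Y=\Gamma\backslash G$, and let $R$ denote right translation. Write $n(x)$ and $a(y)$ for the maps $z\mapsto z+x$ and $z\mapsto yz$, put $a_s=a(e^s)$, and let $k_\theta$ be the rotation about $i$ through the angle $\theta$. The principal series $\pi_t$ acts on $L^2(\mathbb{R}/2\pi\mathbb{Z})$ by
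$$
\pi_t(g)v(\theta)=|(g^{-1})'(\theta)|^{1/2+it}v(g^{-1}\theta).
$$
The subrepresentation of $L^2(Y)$ generated by $f$ is isomorphic to $\pi_T$, with $f$ corresponding to the function $1$. We call this the circle model.

Let $H_0$ and $\Theta$ generate $a_s$ and $k_\theta$, and put $H_\alpha={\rm Ad}(k_\alpha)H_0=H_0\cos\alpha+H_{\pi/2}\sin\alpha$. In the circle model, $\Theta$ acts by $-\partial_\theta$ and $H_\alpha$ acts by
$$
\sin(\theta-\alpha)\partial_\theta+(\hf+iT)\cos(\theta-\alpha).
$$
Give $G$ the left-invariant metric for which $H_0,H_{\pi/2},\Theta$ are orthonormal. The ball $\BB(r)$ of radius $r$ about the identity is invariant under conjugation by rotations. For $Z$ in the Lie algebra, let $\ell(Z)$ be its $H_0$-coordinate.

Put $Q=\lfloor T^{1/2}\rfloor$. A \emph{packet} is a function $\psi$ on $Y$ which corresponds in the circle model to $Q^{1/2}w(Q\theta)$, where $w$ lies in a bounded subset of $C_c^\infty(\mathbb{R})$. Implied constants may depend on this subset. We have $\|\psi\|_2\ll1$, and $\|\psi\|_\infty\ll T^C$ for an absolute $C$ by the Sobolev inequality for cusp forms \cite[Section 2.4]{MV}. The formulas above show that $(H_0-iT)\psi$, $Q^{-1}H_{\pi/2}\psi$ and $Q^{-1}\Theta\psi$ are again packets. Hence for bounded $Z$,
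\begin{equation}\label{packet}
(Z-iT\ell(Z))\psi=\big(1+Q\,|Z-\ell(Z)H_0|\big)\cdot(\text{a packet}).
\end{equation}

For $K\ge1$, choose a smooth probability density $\chi_K$ on $G$ which is invariant under conjugation by rotations, supported in $\BB(2/K)$, and $\gg K^3$ on $\BB(1/K)$, and whose derivatives of order $m$ are $O(K^{3+m})$. The goal of this section is the following.

\begin{prop}\label{PropEntropy}
There is an absolute constant $\delta\in(0,1)$ such that for every packet $\psi$ and $1\le K\le Q$, the function $\rho=R(\chi_K)|\psi|^2$ satisfies
$$
\|\rho\|_2^2\lesssim K^{1-\delta}.
$$
\end{prop}

We begin with the Fourier expansion. Every smooth vector $\phi$ in the representation generated by $f$ can be written as
\begin{equation}\label{Fourier}
\phi(n(x)a(y))=c_f\sum_{n\ne0}\frac{\lambda(|n|)}{|n|^{1/2}}W_\phi(ny)e(nx),\qquad|c_f|^2\asymp\frac1{L(1,\sym^2f)}\lesssim1,
\end{equation}
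where $\phi\mapsto W_\phi$ is an isometry into $L^2(\mathbb{R}^\times,d^\times u)$, with $d^\times u=du/|u|$. This is the Kirillov model; see \cite{BH}. In it, $n(x)a(y)$ sends $W(u)$ to $e(ux)W(uy)$.

\begin{lem}\label{LemKir}
Let $\psi$ be a packet, $1/Q\le r\le4$, $g\in k_\theta\BB(r)$, and $W=W_{R(g)\psi}$.

{\rm (a)} We have $\int|W(u)|^2(1+|u|/T)\,d^\times u\ll1$.

{\rm (b)} If $|\sin\theta|\ge T^\epsilon r$, then $\int_{|u|\le T|\sin\theta|/20}|W(u)|^2d^\times u$ is negligible.

{\rm (c)} We have $|W(u)|^2\ll(|\sin\theta|+r)|u|$.
\end{lem}

\begin{proof}
Let $Z_+=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $Z_-=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. The numbers $\ell_\pm=\ell({\rm Ad}(g^{-1})Z_\pm)$ satisfy $|\ell_\pm|=|\sin\theta|+O(r)$. Since $Z_+$ acts by $2\pi iu$, iterating (\ref{packet}) gives $\|(2\pi u-T\ell_+)^mW\|\ll_mQ^m$. This proves (a) and (b).

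For (c), let $W_-=W_{Z_-R(g)\psi}$, so that $\|W_-\|\ll T(|\sin\theta|+r)$ by (\ref{packet}). The element $H_0$ acts by $\vartheta=u\partial_u$, and the Casimir element $H_0^2-H_0+Z_+Z_-$ acts by $-\frac14-T^2$. So for $u>0$, the function $v=u^{-1/2}W$ satisfies
$$
(\vartheta^2+T^2)v=-2\pi iu^{1/2}W_- .
$$
Let $J=|\vartheta v|^2+T^2|v|^2$. Then $\int_0^\infty J\,du\ll T^2$ and $|J'|\le4\pi J^{1/2}u^{-1/2}|W_-|$. By Cauchy--Schwarz, $\sup J\le\int_0^\infty|J'|\,du\ll T\|W_-\|$, which is the required bound. The case $u<0$ is the same.
\end{proof}

\begin{lem}\label{LemCube}
We have $\int_Y\rho^3\lesssim K^2$ and $\int_Y\rho^2\lesssim K$.
\end{lem}

\begin{proof}
Since $\int\rho\ll1$, the second bound follows from the first. Let
$$
P_\theta(u)=K^3\int_{\BB(3/K)}|W_{R(k_\theta h)\psi}(u)|^2dh,\qquad C_m(y,\theta)=\sum_{n\ne0}\frac{\lambda(|n|)^m}{|n|}P_\theta(ny),
$$
and define $P^*_\theta$ like $P_\theta$ but with $\BB(4/K)$.

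Let $g=n(x)a(y)k_\theta$ with $y\ge\frac12$. If $|x'|\le cy/K$ for a small constant $c$, then $g\BB(2/K)\subset n(x')g\BB(3/K)$. Integrating over $x'$ and using (\ref{Fourier}), we get $\rho(g)\lesssim(1+K/y)C_2$. Also $\int_0^1\rho\,dx\lesssim C_2$. By H\"older's inequality,
\begin{equation}\label{cube}
\int_0^1\rho(n(x)a(y)k_\theta)^3dx\lesssim(1+K/y)^2C_0^2C_6 .
\end{equation}

We have $P_\theta(u)\le P^*_\theta(ue^s)$ for $|s|\le1/K$. Averaging over $s$ and summing over $n$ gives
$$
C_0\ll\int P^*_\theta(u)\Big(1+K\min\Big(1,\frac y{|u|}\Big)\Big)d^\times u .
$$
Thus $C_0\ll K$. We claim that also $C_0\lesssim y$. If $|\sin\theta|\ge4T^\epsilon/K$, then Lemma \ref{LemKir}(b) restricts the integral to $|u|\gg T/K\ge K$, and the claim follows. Otherwise $P_\theta^*(u)\ll T^\epsilon|u|/K$ by Lemma \ref{LemKir}(c). Then the range $|u|\le Ky$ contributes $O(T^\epsilon y\log T)$, and the rest contributes $O(1)$.

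So (\ref{cube}) is $\lesssim K^2C_6$. Finally, by (\ref{sixth}) and Lemma \ref{LemKir}(a),
$$
\int_{1/2}^\infty C_6\frac{dy}{y^2}=\int P_\theta(u)\frac1{|u|}\sum_{1\le n\le2|u|}\lambda(n)^6\,d^\times u\lesssim1 .
$$
The region $0\le x\le1$, $y\ge\frac12$ covers $Y$, so the lemma follows.
\end{proof}

To improve on Lemma \ref{LemCube}, we decompose $\rho$ spectrally. We identify $Y$ with $PGL_2(\mathbb{Z})\backslash PGL_2(\mathbb{R})$. The space $L^2(Y)$ is the sum of the constants, the continuous spectrum, and the cuspidal representations $\sigma$ of level one. Each $\sigma$ is tempered at infinity, and is generated by a Maass form $u_j$ or by a holomorphic form of weight $k$. We put $t_\sigma=t_j$ or $t_\sigma=k/2$ accordingly, and write $\rho_\sigma$ for the projection of $\rho$ onto $\sigma$.

\begin{lem}\label{LemSpec}
For $t_\sigma\le T$, we have $\|\rho_\sigma\|_2^2\lesssim t_\sigma^{5/6}$. For $1\le U\le T$, the projection of $\rho$ onto the continuous spectrum with $|t|\le U$ has squared norm $\lesssim U^{5/6}$.
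\end{lem}

\begin{proof}
We have $\|\rho_\sigma\|_2=\langle|\psi|^2,\phi\rangle$, where $\phi$ is the image of a unit vector of $\sigma$ under $R(\chi_K)^*$. Thus $\|\phi\|_2\le1$, and the Sobolev norms of $\phi$ are bounded by powers of $T$. Ichino's formula \cite{Ic} gives
$$
|\langle|\psi|^2,\phi\rangle|^2\ll\frac{|L(\frac12,\sigma)L(\frac12,\sym^2f\times\sigma)|}{L(1,\sym^2f)^2L(1,\sym^2\sigma)}\int_{PGL_2(\mathbb{R})}|\langle R(g)\psi,\psi\rangle|^2|\langle R(g)\phi,\phi\rangle|\,dg .
$$
By Ivi\'c \cite{Iv} and Peng \cite{Pe} (see also \cite{JM}), we have $L(\frac12,\sigma)\lesssim t_\sigma^{1/3}$. Convexity gives $L(\frac12,\sym^2f\times\sigma)\lesssim Tt_\sigma^{1/2}$. So it remains to show that the integral is $\lesssim1/T$. For bounds of this kind see \cite{Ne}; we give a direct argument.

By the decay of tempered matrix coefficients \cite{CHH}, the range $d(i,gi)>D=B\log T$ contributes $O(1/T)$ if $B$ is a large constant. Treating the two components of $PGL_2(\mathbb{R})$ separately, we are reduced to showing that for unit vectors $v,v'$ in the circle model,
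$$
I:=\int_{g\in G,\ d(i,gi)\le D}|\langle\pi_T(g)v,v'\rangle|^2dg\ll\frac DT .
$$
Let $\beta(g)$ be the complex conjugate of $\langle\pi_T(g)v,v'\rangle$, restricted to this domain, and put $m(t)=\langle\pi_t(\beta)v,v'\rangle$. Then $m(T)=\|\beta\|_2^2=I$. The Plancherel formula for $G$ gives $\int_{T/2}^{2T}|m(t)|^2dt\ll I/T$. By the definition of $\pi_t$, the function $m$ has Fourier transform supported in $[-D,D]$, and it is bounded by a power of $T$. Hence Bernstein's inequality gives $I^2=|m(T)|^2\ll DI/T+T^{-2}$, as required.

For the continuous spectrum we may replace $\rho$ by $|\psi|^2$, because $R(\chi_K)$ is a contraction on every representation. Unfold the Eisenstein series of each weight using (\ref{Fourier}), and sum over the weights by Parseval's identity. The squared norm is then
$$
\lesssim\int_0^U\LL(t)\,dt\cdot\int_0^{2\pi}\Big(\int|W_{R(k_\theta)\psi}(u)|^2|u|^{-1/2}d^\times u\Big)^2d\theta .
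$$
By Lemma \ref{LemKir} with $r=1/Q$, the innermost integral is $\lesssim(Q+T|\sin\theta|)^{-1/2}$. So the second factor is $\lesssim1/T$. The approximate functional equation and the mean value theorem for Dirichlet polynomials give $\int_0^U|L(\frac12+it,\sym^2f)|^2dt\lesssim TU^{1/2}$. With Weyl's bound for $\zeta(\frac12+it)$, the first factor is $\lesssim TU^{5/6}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropEntropy}]
By Lemma \ref{LemCube}, we may assume that $K\ge T^\epsilon$. The Hecke operators $T_n$ are self-adjoint on $L^2(Y)$, preserve positivity, and commute with $R$. Since $\rho(g)^{1/2}$ is the norm of $h\mapsto\psi(gh)$ in $L^2(\chi_K\,dh)$, and $T_n\psi=\lambda(n)\psi$, Minkowski's inequality gives
$$
|\lambda(n)|\,\rho^{1/2}\le T_n(\rho^{1/2}).
$$
Let $P=K^{1/3}$. As in \cite{IS}, we use the relation $\lambda(p)^2-\lambda(p^2)=1$. It shows that there are $j\in\{1,2\}$ and a set $\mathcal{P}$, containing at least half of the primes in $[P,2P]$, such that $|\lambda(p^j)|\ge\frac12$ for all $p\in\mathcal{P}$. Put
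$$
\Am=\frac1{|\mathcal{P}|}\sum_{p\in\mathcal{P}}T_{p^j}.
$$
Then $\rho^{1/2}\le2\Am(\rho^{1/2})$, and so
\begin{equation}\label{key}
\int_Y\rho^{3/2}\le2\langle\rho,\Am(\rho^{1/2})\rangle=2\langle\Am\rho,\rho^{1/2}\rangle\ll\|\Am\rho\|_2 .
\end{equation}

We now show that the eigenvalue $\Am(\sigma)$ of $\Am$ on $\sigma$ is rarely large. The representations $\sym^j\sigma$ are cuspidal and pairwise distinct \cite{GJ, Ra}. By the large sieve of Thorner and Zaman \cite{TZ}, there is an absolute constant $B\ge1$ such that
\begin{equation}\label{sieve}
\sum_{t_\sigma\le U}\Big|\sum_{n\le N}a_n\lambda_{\sym^j\sigma}(n)\Big|^2\ll_\epsilon(NU)^\epsilon(N+U^B)\sum_{n\le N}|a_n|^2
\end{equation}
for all complex $a_n$. Let $r=\lceil6B\rceil$, so that $P^r\ge K^{2B}$. The coefficient $\lambda_{\sym^j\sigma}(p^m)$ is a fixed monic polynomial of degree $m$ in $\lambda_{\sym^j\sigma}(p)=\lambda_\sigma(p^j)$. Therefore
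$$
\Big(\sum_{p\in\mathcal{P}}\lambda_\sigma(p^j)\Big)^r=\sum_{n\le(2P)^r}a_n\lambda_{\sym^j\sigma}(n),
$$
where $a_n$ is independent of $\sigma$ and supported on products of $m\le r$ primes of $\mathcal{P}$. In a term of the expansion which contributes to $a_n$, any prime not dividing $n$ occurs at least twice if it occurs at all. Hence $a_n\ll P^{(r-m)/2}$ and $\sum|a_n|^2\ll P^r$. So (\ref{sieve}) gives
\begin{equation}\label{rare}
\sum_{t_\sigma\le K^2}|\Am(\sigma)|^{2r}\lesssim1 .
\end{equation}

Applying powers of the Casimir element to $\chi_K$ shows that the spectral parameters larger than $T^\epsilon K$ contribute a negligible amount to $\|\Am\rho\|_2^2$. The constants contribute $O(P^2)$. On the continuous spectrum $\Am$ has norm at most $3$, so by Lemma \ref{LemSpec} this part contributes $\lesssim K^{5/6}$. For the cuspidal part, H\"older's inequality, (\ref{rare}) and Lemmas \ref{LemCube} and \ref{LemSpec} give
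$$
\sum_\sigma|\Am(\sigma)|^2\|\rho_\sigma\|_2^2\le\Big(\sum_\sigma|\Am(\sigma)|^{2r}\|\rho_\sigma\|_2^2\Big)^{\frac1r}\|\rho\|_2^{2-\frac2r}\lesssim K^{\frac5{6r}+1-\frac1r},
$$
where the sums are over $t_\sigma\le T^\epsilon K$. Thus $\|\Am\rho\|_2^2\lesssim K^{1-1/(6r)}$. Finally, by H\"older's inequality, (\ref{key}) and Lemma \ref{LemCube},
$$
\int_Y\rho^2\le\Big(\int_Y\rho^{3/2}\Big)^{2/3}\Big(\int_Y\rho^3\Big)^{1/3}\lesssim K^{1-\frac1{18r}}.
$$
This proves the proposition with $\delta=1/(18r)$.
\end{proof}

\section{Proof of Theorems \ref{ThmCusp} and \ref{ThmMean}}

We keep the notation of Section \ref{SecPackets}. By (\ref{coeff}), Theorem \ref{ThmMean} is a consequence of the following.

\begin{prop}\label{PropVar}
Fix $\eta>0$. For $1\le U\le T^{1-\eta}$, we have
$$
\nu([U,2U])\lesssim U^{-\delta}+(U/T)^\delta .
$$
\end{prop}

\begin{proof}
Let $0<\epsilon<\eta/2$, and let $u\in L^2(X)$ have norm one and spectral parameters in $[U,2U]$. We must bound $|\langle f^2,u\rangle|^2$. As a function on $Y$, the derivatives of $u$ of order $m$ have norm $O(U^m)$.

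Choose $w\in C_c^\infty(\mathbb{R})$ with $\sum_mw(x-2\pi m)=1$, let $\psi$ be the corresponding packet, and put $\psi_\omega=R(k_\omega)\psi$. Then $f=Q^{-1/2}\sum_\omega\psi_\omega$, where $\omega$ runs over the multiples of $2\pi/Q$ modulo $2\pi$. Hence
\begin{equation}\label{pairs}
f^2=\frac1Q\sum_{\omega,\omega'}\psi_\omega\overline{\psi_{\omega'}} .
\end{equation}
By (\ref{packet}), for every $\alpha$ and $m$,
\begin{equation}\label{freq}
\big\|(H_\alpha-iT\cos(\omega-\alpha))^m\psi_\omega\big\|_\infty\ll_mT^C(1+Q|\sin(\omega-\alpha)|)^m .
\end{equation}
We use this to integrate by parts along $H_\alpha$. Suppose that in a product of functions, each application of $H_\alpha-ic_l$ to the $l$th factor costs $O(D)$. Then the integral of the product over $Y$ is negligible unless $|\sum c_l|\le T^{\epsilon/2}D$.

Taking $\alpha=0$ and $\alpha=\pi/2$, with $D=Q+U$, we see that only the pairs with $|\omega-\omega'|\le T^\epsilon\max(1/Q,U/T)$ contribute to $\langle f^2,u\rangle$. We split them into two ranges. Below, $\Psi$ denotes a sum of $O(1)$ functions $|\psi'|^2$ with $\psi'$ a packet. By Proposition \ref{PropEntropy},
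\begin{equation}\label{Psi}
\|R(\chi_K)\Psi\|_2^2\lesssim K^{1-\delta}\qquad(1\le K\le Q).
\end{equation}

\smallskip

\emph{Pairs with $|\omega-\omega'|\le T^\epsilon/Q$.} Since $u$ is invariant under rotations, these pairs contribute $O(T^\epsilon)$ terms $\langle\Phi,u\rangle$, where $\Phi=\psi\overline{\psi_\xi}$ and $|\xi|\le T^\epsilon/Q$. When we differentiate $\Phi$, the leading terms $\pm iT\ell(Z)$ from the two factors nearly cancel. So by (\ref{packet}), each derivative of $\Phi$ costs $O(T^\epsilon Q)$, and
\begin{equation}\label{Phi}
|\Phi|+|H_0\Phi|\ll T^{2\epsilon}(\Psi+R(k_\xi)\Psi).
\end{equation}
Powers of the Casimir element show that $\langle\Phi,u\rangle$ is negligible unless $U\le T^{2\epsilon}Q$, which we now assume.

From the identity $\Phi(g)=\int_0^1(\Phi-(1-s)H_0\Phi)(ga_s)\,ds$ we get
$$
\langle\Phi,u\rangle=\langle\Phi,v_0\rangle-\langle H_0\Phi,v_1\rangle,\qquad v_l=\int_0^1(1-s)^lR(a_{-s})u\,ds .
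$$
We claim that $\|v_l\|_2\ll U^{-1/2}$. It is enough to check this for the vector $1$ in $\pi_t$ with $U\le t\le2U$. We have
$$
\pi_t(a_{-s})1(\theta)=e^{-(1/2+it)\phi(s)},\qquad\phi(s)=\log(\cosh s+\sinh s\cos\theta).
$$
Since $\phi''=1-\phi'^2\ge0$, the first and second derivative tests bound the integral over $s$ by $O(t^{-1/2})$, uniformly in $\theta$. This proves the claim.

Let $\beta$ be a function on the Lie algebra with integral one and many vanishing moments, supported in $|Z|\le T^{-\epsilon}/U$ and bounded by $O((T^\epsilon U)^3)$. The derivatives of $v_l$ of order $m$ have norm $O(U^m)$. So by Taylor's formula, $\int\beta(Z)R(\exp Z)v_l\,dZ$ differs from $v_l$ by as large a negative power of $T$ as we wish. We move this averaging operator to the other side of the inner product, and majorize it by $T^{O(\epsilon)}R(\chi_K)$ with $K=\min(U,Q)$. By (\ref{Phi}) and (\ref{Psi}),
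$$
|\langle\Phi,u\rangle|^2\ll T^{O(\epsilon)}U^{-1}K^{1-\delta}\ll T^{O(\epsilon)}U^{-\delta}.
$$

\smallskip

\emph{Pairs with $T^\epsilon/Q<|\omega-\omega'|\le T^\epsilon U/T$.} We divide these into $O(\log T)$ classes. In each class, $\omega$ lies in a fixed eighth of the circle, $\omega-\omega'$ has a fixed sign, and $\gamma<|\omega-\omega'|\le2\gamma$ for some $T^\epsilon/Q\le\gamma\le T^\epsilon U/T$. Let $S$ be the part of (\ref{pairs}) coming from one class. It suffices to show that $\|S\|_2^2\ll T^{O(\epsilon)}\gamma^\delta$.

Consider the inner product of two terms of $S$, indexed by $(\omega_l,\omega_l')=(m_l+d_l,m_l-d_l)$ for $l=1,2$. For this product of four functions, the sum of the frequencies in (\ref{freq}) has absolute value
$$
2T\,|\sin(m_1-\alpha)\sin d_1-\sin(m_2-\alpha)\sin d_2| .
$$
With $\alpha=m_1$, we find that the inner product is negligible unless
$$
T\gamma|m_1-m_2|\ll T^{\epsilon/2}Q(\gamma+|m_1-m_2|).
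$$
Since $Q\gamma\ge T^\epsilon$, this forces $m_1-m_2\ll T^{\epsilon/2}/Q$. Then $\alpha=m_1-\pi/2$ forces $d_1-d_2\ll T^{\epsilon/2}/Q$. So each term interacts with $O(T^\epsilon)$ others, and up to a negligible error,
$$
\|S\|_2^2\ll\frac{T^\epsilon}Q\sum_{\gamma<|\omega|\le2\gamma}\int_Y|\psi(g)|^2|\psi(gk_\omega)|^2dg .
$$

By (\ref{packet}) and the one-dimensional Sobolev inequality,
$$
|\psi(g)|^2\ll\int_0^1\Psi(ga_{s'})\,ds',\qquad|\psi(gk_\omega)|^2\ll Q\int_{|\theta-\omega|\le1/Q}\int_0^1\Psi(gk_\theta a_s)\,ds\,d\theta .
$$
In the coordinates $h=a_{-s'}k_\theta a_s$, Haar measure is a constant times $|\sin\theta|\,ds'd\theta\,ds$. Therefore
$$
\|S\|_2^2\ll\frac{T^\epsilon}\gamma\int_{\mathcal{T}}\langle\Psi,R(h)\Psi\rangle\,dh,
$$
where $\mathcal{T}$ is a union of $O(1/\gamma)$ sets $a_s\BB(C\gamma)$ with $|s|\le1$. Let $K=c/\gamma$ for a small constant $c$, and put $\rho=R(\chi_K)\Psi$. For every $h'\in\BB(\gamma)$, we have
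$$
\int_{a_s\BB(C\gamma)}\Psi(gh)\,dh\ll\gamma^3\rho(gh'a_s).
$$
Multiply by $\Psi(g)$, integrate over $g$, and average over $h'$. This shows that each of the sets contributes $\ll\gamma^3\langle\rho,R(a_s)\rho\rangle\le\gamma^3\|\rho\|_2^2$ to the integral over $\mathcal{T}$. By (\ref{Psi}), we conclude that $\|S\|_2^2\ll T^{2\epsilon}\gamma K^{1-\delta}\ll T^{2\epsilon}\gamma^\delta$.
\end{proof}

We can now prove Theorem \ref{ThmCusp}. By Lemma \ref{LemLocal}(b), we have $A_K\ll K$ and $f\ll T^{1/2}$ on $\Omega'$. By (\ref{coeff}) and convexity, $\nu([0,1])\lesssim1$. Fix a small $\eta>0$ and let $T^{2\eta}\le V\ll T^{1/2}$. Then Proposition \ref{PropTail} applies with $N=K_0=V^{1/2}$, and together with Proposition \ref{PropVar} it gives
$$
V^4\,\mu\{z\in\Omega:|f(z)|>V\}\lesssim K_0^{-\delta}+(T^{\eta/2}/N)^\delta\ll T^\eta V^{-\delta/2}.
$$
Summing over dyadic $V$, we obtain $\int_\Omega|f|^{4+\delta/2}d\mu\lesssim T^{10\eta}$. This proves Theorem \ref{ThmCusp} with $p=4+\delta/2$.

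\section{Proof of Theorem \ref{ThmSix}}

Here $f$ is either a cusp form or an Eisenstein series. Let $M=T^\epsilon$, and let $K$ run over the powers of $2$ in $[1,T^{1-\epsilon}]$. If $z\in\Omega$ has $A_K(z)\le M$ for all such $K$, then $f(z)^2\ll T^{2\epsilon}$ by Lemma \ref{LemLocal}(b). These points contribute $O(T^{6\epsilon})$ to the sixth moment.

Let $\Omega_K$ be the set of $z\in\Omega$ for which $K$ is the least power of $2$ with $A_K(z)>M$. It is empty for $K\le4$, since then $A_K\lesssim1$. Choose a maximal $1/K$-separated subset $\mathcal{Z}$ of $\Omega_K$. For $z\in\mathcal{Z}$ we have $A_{K/2}(z)\le M$, so Lemma \ref{LemLocal}(c) gives
$$
\int_{B(z,1/K)}f^6\,d\mu\ll TK^{-3}M^3 .
$$
On the other hand, $A_{K/4}\gg M$ on $B(z,1/K)$ by Lemma \ref{LemLocal}(a). Since $b\lesssim1$, it follows that $\MM_{K/4}F\gg M$ there. These balls have bounded overlap, and so
$$
|\mathcal{Z}|\ll K^2M^{-2}\int_0^\infty h_{K/4}(t)^2d\nu(t).
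$$
They also cover $\Omega_K$. Multiplying the two bounds, summing over $K$ and using (\ref{hK}), we get
$$
\int_\Omega f^6\,d\mu\ll T^{6\epsilon}+MT\sum_K\frac1K\int_0^\infty h_{K/4}(t)^2d\nu(t)\ll T^{6\epsilon}+T^{1+\epsilon}\int_0^T\frac{d\nu(t)}{1+t}.
$$
Now (\ref{coeff}) gives (\ref{six}). Under GLH, the right hand side of (\ref{six}) is $\lesssim1$ by Weyl's law.

It remains to prove (\ref{sixavg}). Let $t_j,|t|\le2T$. By the approximate functional equation and the mean value theorem for Dirichlet polynomials,
$$
\int_T^{2T}|L(\hf+2i\tau,u_j)|^2d\tau\lesssim T,\qquad\int_T^{2T}|\zeta(\hf+it\pm2i\tau)|^4d\tau\lesssim T .
$$
So by (\ref{six}), the left hand side of (\ref{sixavg}) is
$$
\lesssim1+\sum_{t_j\le2T}\frac{L(\frac12,u_j)^2}{t_j^2}+\int_0^{2T}\frac{|\zeta(\frac12+it)|^4}{1+t^2}\,dt .
$$
This is $\lesssim1$ by the spectral large sieve and the fourth moment of $\zeta(s)$.

\end{document}
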